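\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb,booktabs,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\OO}{{\rm O}}
\newcommand{\opt}{{\rm opt}}
\newcommand{\gain}{{\rm gain}}
\newcommand{\gap}{{\rm gap}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Making Bipartite Graphs DM-irreducible in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A bipartite graph is DM-irreducible when its Dulmage--Mendelsohn decomposition is trivial.
B\'erczi, Iwata, Kato, and Yamaguchi showed how to find a smallest set of new edges that makes
a graph with $m$ edges and at most $n$ vertices per side DM-irreducible in $\OO(nm)$ time.
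For unbalanced graphs they also solved the minimum-cost version.

We solve both problems deterministically in almost-linear time.
First, we reduce the unweighted problem to $\OO(\log n)$ bipartite matching computations.
This gives the bound $\OO(n)+m^{1+o(1)}$, and a combinatorial variant runs in $\OO(n+m\sqrt n)$ time.
Conversely, the problem is at least as hard as computing the size of a maximum bipartite matching.
Secondly, we solve weighted graphic matroid intersection, with $m$ elements and integer weights
bounded by $C$, in $m^{1+o(1)}\log^2C$ time.
This improves on the bounds of Gabow and Xu (1989), also in the unweighted case,
and gives the result for minimum-cost augmentation.
\end{abstract}

\section{Introduction}
The Dulmage--Mendelsohn decomposition splits a bipartite graph into components
according to its maximum matchings.
The graph is {\em DM-irreducible} if there is just one nonempty component.
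B\'erczi, Iwata, Kato, and Yamaguchi~\cite{BIKY} introduced the following problem,
which contains the strong connectivity augmentation of Eswaran and Tarjan~\cite{ET}.
\begin{description}
  \setlength{\itemsep}{0mm}
\item[\underline{Problem (DMI)}]
\item[Input:] A bipartite graph $G=(V^+,V^-;E)$.
\item[Goal:] Add as few edges between $V^+$ and $V^-$ as possible to obtain a DM-irreducible graph.
\end{description}
We write $\opt(G)$ for the optimal value, and put $\ell:=|V^+|$, $n:=|V^-|$, and $m:=|E|$.
We assume $1\le\ell\le n$ and $n\ge2$, which excludes only trivial cases.
The graph is {\em balanced} if $\ell=n$ and {\em unbalanced} if $\ell<n$.

Besides min-max formulas, the paper \cite{BIKY} gives three algorithms.
Problem (DMI) is solved there in $\OO(nm)$ time in general,
and in $\OO(n+m\sqrt\ell\log\ell)$ time for unbalanced graphs.
The minimum-cost version is solved in $\OO(n^2\ell)$ time for unbalanced graphs;
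for balanced graphs it is NP-hard.
We replace all three bounds by bounds that are almost linear in the input size.

\subsection{Summary of main results}
All algorithms below are deterministic.
Our first result reduces Problem (DMI) to bipartite matching.

\begin{theorem}\label{thm:main}
  Problem {\rm (DMI)} can be solved
  \begin{enumerate}
    \setlength{\itemsep}{0mm}
  \item[{\rm (a)}] by computing at most $2\lfloor\log_2\ell\rfloor+3$ maximum matchings in subgraphs of $G$
    and spending $\OO(n+m\log 2\ell)$ additional time, and hence in $\OO(n)+m^{1+o(1)}$ time;
  \item[{\rm (b)}] by a combinatorial algorithm in $\OO(n+m\sqrt\ell)$ time.
  \end{enumerate}
\end{theorem}

A simple converse shows that the two problems have the same complexity up to a logarithmic factor.

\begin{theorem}\label{thm:converse}
  Given a bipartite graph $H$ with $p\ge1$ vertices on each side,
  one can construct in linear time a balanced bipartite graph $G$
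  such that the maximum size of a matching in $H$ is $p-\opt(G)$.
\end{theorem}

The second result concerns costs.
Here $C\ge2$, and arithmetic on integers with $\OO(\log nC)$ bits takes unit time.

\begin{theorem}\label{thm:cost}
  Let $G$ be unbalanced, and let $L\subseteq(V^+\times V^-)\setminus E$ be a list of edges
  with integer costs in $[0,C]$.
  In $\OO(n)+(m+|L|)^{1+o(1)}\log^2C$ time one can find a cheapest $F\subseteq L$
  such that $G+F$ is DM-irreducible, or decide that there is none.
\end{theorem}

If every missing edge is allowed, as in \cite{BIKY}, the bound is $(n\ell)^{1+o(1)}\log^2C$.
We obtain Theorem~\ref{thm:cost} from a general result.
\begin{description}
  \setlength{\itemsep}{0mm}
\item[\underline{Problem (GMI)}]
\item[Input:] Multigraphs $H_1,H_2$ without isolated vertices on a common edge set $E$,
  and $w\colon E\to\ZZ$.
\item[Goal:] Find a {\em common forest} (a subset of $E$ acyclic in both graphs) of maximum weight.
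\end{description}

\begin{theorem}\label{thm:gmi}
  Problem {\rm (GMI)} with $|E|=m$ and $\|w\|_\infty\le C$ can be solved in $m^{1+o(1)}\log^2C$ time,
  counting arithmetic on integers with $\OO(\log mC)$ bits at unit cost.
\end{theorem}

For polynomially bounded costs, the exponents in Theorems~\ref{thm:main}(a), \ref{thm:cost},
and~\ref{thm:gmi} are best possible.
Two questions remain open.
We do not know whether a constant number of matchings suffices in Theorem~\ref{thm:main}(a).
Also, Theorem~\ref{thm:cost} needs integer costs and depends on $\log C$,
whereas the $\OO(n^2\ell)$ bound of \cite{BIKY} holds for real costs.

\subsection{Related work}
We know of no earlier improvement of the $\OO(nm)$ bound for Problem (DMI).
Norose and Yamaguchi~\cite{NY} studied the different problem of finding
a small DM-irreducible spanning subgraph.

Theorem~\ref{thm:main} rests on finding a base of a hypergraphic matroid \cite{Lorea}.
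Ba\"iou and Barahona~\cite{BB} treat these matroids by minimum cut computations.
The closest precedent for our method is the algorithm of Arkhipov and Kolmogorov~\cite{AK},
which packs $k$ forests in a graph by $\OO(k\log n)$ rounds of maximum flow and contraction.
Our progress argument is a halving in the style of Bor\r{u}vka.

For Problem (GMI) on $\nu$ vertices, Gabow and Xu~\cite{GX} obtained
$\OO(m\sqrt\nu\log\nu)$ time without weights and $\OO(m\sqrt\nu\log^2\nu\log\nu C)$ time with weights.
Blikstad, Mukhopadhyay, Nanongkai, and Tu~\cite{BMNT} matched the former up to logarithmic factors,
and Terao's account of November 2026~\cite{Terao} lists nothing faster.

Several recent papers use a flow to perform many exchanges at a fixed tree or family of forests.
These include the work of Fleischmann, Li, Saranurak, and Wang~\cite{FLSW} on directed minimum cuts,
of Chandrasekaran and Sagar~\cite{CS} on the cut hierarchy,
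and of Gholami et al.~\cite{Gholami} on arboricity.
Our Lemma~\ref{lem:route} belongs to this circle of ideas.
We also use weight scaling as in \cite{GX}, Frank's weight splitting~\cite{Frank},
and the familiar principle of repeatedly solving an approximate residual problem.
The step that gives exact integral solutions is to use the flow only to select a small minor,
which is then solved recursively.

\subsection{Organization}
Section~\ref{sec:prelim} collects the known results that we use.
Section~\ref{sec:dmi} proves Theorems~\ref{thm:main} and~\ref{thm:converse}.
Section~\ref{sec:gmi}, which is independent of Section~\ref{sec:dmi}, proves Theorem~\ref{thm:gmi}.
Section~\ref{sec:cost} deduces Theorem~\ref{thm:cost}.

\section{Preliminaries}\label{sec:prelim}
\subsection{DM-irreducibility and strong connectivity}
Let $\Gamma(X)$ denote the set of neighbors in $G$ of a subset $X$ of one side.
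For a matching $M$, the digraph $G(M)$ has all edges of $G$ directed from $V^+$ to $V^-$,
together with the reverse of each edge of $M$.
A strongly connected component is a {\em source} if no arc enters it, and a {\em sink} if no arc leaves it.

\begin{lemma}[{see \cite[Sections 2.3, 3.2, and 4.1]{BIKY}}]\label{lem:DM}\leavevmode
  \begin{enumerate}
    \setlength{\itemsep}{0mm}
  \item[{\rm (a)}] $G$ is DM-irreducible if and only if $|\Gamma(X)|\ge|X|+1$
    for all nonempty $X\subseteq V^+$ with $|X|<n$.
    If $G$ is balanced, the same holds with $V^-$ in place of $V^+$.
  \item[{\rm (b)}] If $G$ is balanced and $M$ is a perfect matching,
    then $G$ is DM-irreducible if and only if $G(M)$ is strongly connected.
  \item[{\rm (c)}] If $G$ is unbalanced, then $G$ is DM-irreducible if and only if
    it contains a forest in which every vertex of $V^+$ has degree exactly two.
  \end{enumerate}
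\end{lemma}

Given a maximum matching, DM-irreducibility can be tested in linear time \cite[Section 2.2]{BIKY}.

\begin{theorem}[Eswaran--Tarjan \cite{ET}]\label{thm:ET}
  A digraph with $s$ sources and $t$ sinks can be made strongly connected
  by adding at most $\max\{s,t\}$ arcs, which can be found in linear time.
\end{theorem}

\subsection{Matchings, flows, and forests}
We use three standard facts on bipartite matchings; see \cite{Schrijver}.
First, given a maximum matching and a matching $M$, one can find in linear time
a maximum matching covering all vertices covered by $M$.
Secondly, for matchings $M_1,M_2$, one can find in linear time a matching
covering the ends of $M_1$ in $V^+$ and the ends of $M_2$ in $V^-$ (Mendelsohn--Dulmage).
Thirdly, a phase of the Hopcroft--Karp algorithm \cite{HK} takes linear time and uncovers no vertex,
and after $p$ phases from any initial matching the size is within $\ell/p$ of the maximum.

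In a digraph with a specified vertex $r$, the vertices $v$ that are reachable from $r$
and remain so after the deletion of any one vertex other than $r$ and $v$
can be found in linear time from the dominator tree~\cite{Dom}.

\begin{theorem}[van den Brand et al.~\cite{Flow}]\label{thm:flow}
  In a network with $m$ arcs, integer capacities and demands bounded by $U$,
  and integer costs bounded by $C$ in absolute value $(U,C\ge2)$,
  an integral minimum-cost flow can be found deterministically in $m^{1+o(1)}\log U\log C$ time.
\end{theorem}

We identify sets with their incidence vectors when convenient.
For a multigraph $H$, let $P(H)$ be the convex hull of its forests,
and let $E[X]$ be the set of edges with both ends in $X$.

\begin{theorem}[Edmonds \cite{Edmonds}; see \cite{Schrijver}]\label{thm:Edmonds}
  $P(H)$ consists of the vectors $x\ge0$ with $x(E[X])\le|X|-1$ for all nonempty vertex sets $X$.
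  For multigraphs $H_1,H_2$ on the same edge set,
  $P(H_1)\cap P(H_2)$ is the convex hull of the common forests.
\end{theorem}

\section{Solving Problem (DMI) via Bipartite Matching}\label{sec:dmi}
\subsection{Reduction to hypergraphic matroids}
Let $A$ be a side of $G$ and $B$ the other side.
Call $J\subseteq A$ {\em independent} if $|\Gamma(X)|\ge|X|+1$ for every nonempty $X\subseteq J$.
The independent sets form a matroid on $A$, namely the hypergraphic matroid
of the hyperedges $\Gamma(\{a\})$, $a\in A$ \cite{Lorea}.
Let $\rho(A)$ be its rank.
By Hall's theorem every independent set is covered by a matching, so $\rho(A)\le\ell$.

For a matching $M$, let $D(M)$ be obtained by directing $M$ from $A$ to $B$
and all other edges from $B$ to $A$.
The vertices of $B$ not covered by $M$ are the {\em roots}.
Write $M[X]$ for the set of partners of the vertices in $X$.

\begin{lemma}\label{lem:reach}
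  Let $J$ be the set of ends of $M$ in $A$.
  Then $J$ is independent if and only if every vertex of $J$ is reachable from a root in $D(M)$.
\end{lemma}

\begin{proof}
Let $X$ be the set of unreachable vertices of $J$.
If $ba$ is an arc with $a\in X$, then $b$ is unreachable.
So $b$ is not a root, and its partner belongs to $X$.
Thus $\Gamma(X)=M[X]$, and $J$ is dependent unless $X=\emptyset$.
Conversely, if $\emptyset\ne X\subseteq J$ and $|\Gamma(X)|\le|X|$, then $\Gamma(X)=M[X]$.
The set $X\cup M[X]$ then contains no root and has no entering arc.
\end{proof}

Let $\iota(A)$ be the number of isolated vertices in $A$, and put
\[\sigma(A):=|A|-\rho(A)+\iota(A).\]
The next lemma is a matroid form of the min-max theorems of \cite{BIKY}.
Its construction for balanced graphs is modeled on their algorithm.

\begin{lemma}\label{lem:formula}
  Suppose that $G$ is not DM-irreducible.
  Then $\opt(G)=\sigma(V^+)$ if $G$ is unbalanced,
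  and $\opt(G)=\max\{\sigma(V^+),\sigma(V^-)\}$ if $G$ is balanced.
  Given a maximum matching and, for each side in this formula, a base with a matching covering it,
  an optimal solution can be found in $\OO(n+m)$ time.
\end{lemma}

\begin{proof}
{[Lower bound]}~
Let $G+F$ be DM-irreducible, let $A$ be a side occurring in the formula,
and let $J$ consist of the vertices of $A$ not incident with $F$.
Since $F\ne\emptyset$, we have $|J|<n$.
By Lemma~\ref{lem:DM}(a), $J$ is independent in $G$,
and each isolated vertex in $A$ is incident with at least two edges of $F$.
Hence $|F|\ge|A\setminus J|+\iota(A)\ge\sigma(A)$.

\medskip
[Unbalanced case]~
Let $J\subseteq V^+$ be a base, and $M$ a matching whose ends in $V^+$ form $J$.
By Lemma~\ref{lem:reach}, a search from the roots of $D(M)$ gives a forest on $J\cup V^-$
with $n-|J|$ trees, in which every vertex of $J$ has degree two.
Attach each of the $q:=\ell-|J|$ vertices of $V^+\setminus J$ as a leaf,
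by an edge of $G$ if possible and by a new edge otherwise.

Number the trees $T_1,T_2,\dots$ so that those containing attached leaves come first,
and list these leaves as $u_1,\dots,u_q$ in the order of their trees.
Then $u_j$ lies in one of $T_1,\dots,T_j$.
Since $q<n-|J|$, we can join each $u_j$ to a vertex of $V^-$ in $T_{j+1}$.
The result is a forest as in Lemma~\ref{lem:DM}(c),
with at most $\iota(V^+)+q=\sigma(V^+)$ new edges.

\medskip
[Balanced case]~
Let $J^+\subseteq V^+$ and $J^-\subseteq V^-$ be bases.
By the first two facts on matchings in Section~\ref{sec:prelim},
we can find a maximum matching $M$ covering $J^+\cup J^-$.
Let $N$ be any perfect matching of new edges on the uncovered vertices,
and put $D:=(G+N)(M\cup N)$.
Each strongly connected component of $D$ is the vertex set of a subset of $M\cup N$.

We claim that $D$ has at most $\sigma(V^+)-|N|$ sinks.
Let $X$ be the part of a sink in $V^+$.
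Then $|\Gamma(X)|\le|X|$, so $X\not\subseteq J^+$.
If $M$ covers $X$, then $X$ therefore contains one of the $n-\rho(V^+)-|N|$ covered vertices
of $V^+\setminus J^+$.
Otherwise $X$ contains an uncovered vertex $u$, and it suffices to show that $u$ is isolated in $G$.
Let $R$ be the set of vertices other than $u$ that are reachable from $u$ in $G(M)$.
As $M$ is maximum, it covers $R$.
No arc of $G(M)$ enters $u$, so no arc of $D$ leaves $R$.
Since $u$ lies in a sink, $R$ is empty, as required.

Symmetrically, $D$ has at most $\sigma(V^-)-|N|$ sources.
Apply Theorem~\ref{thm:ET}, and move the ends of the added arcs within their components
so that each arc goes from $V^+$ to $V^-$.
By Lemma~\ref{lem:DM}(b), these edges and $N$ form a solution
of size at most $\max\{\sigma(V^+),\sigma(V^-)\}$.
\end{proof}

\subsection{Algorithm description}
It remains to find a base.
The following procedure adds many vertices at once by a matching computation,
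and then takes back at most half of them.
\begin{description}
  \setlength{\itemsep}{.5mm}
\item[\underline{Procedure Base$(G,A)$}]
\item[Output:] A base $J\subseteq A$, and a matching $M$ whose ends in $A$ form $J$.
\item[Step 0.] Discard the isolated vertices. Set $J\leftarrow\emptyset$ and $M\leftarrow\emptyset$.
\item[Step 1.] Compute $Z:=\{\,a\in A\setminus J\mid J\cup\{a\}\text{ is independent}\,\}$.
  If $Z=\emptyset$, return $J$ and $M$.
\item[Step 2.] Find a maximum matching $M'$ of $G[J\cup Z\cup B]$ that covers $J$.
  Let $Y$ be the set of vertices of $Z$ that it covers.
\item[Step 3.] In each source of $D(M')[J\cup Y\cup B]$ other than a root, select one vertex of $Y$.
  Add the unselected vertices of $Y$ to $J$, let $M$ be the set of edges of $M'$ incident with the new $J$,
  and go to Step 1.
\end{description}

\subsection{Correctness}
We first show how to carry out Step 1.

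\begin{lemma}\label{lem:dom}
  Let $J$ be independent, let $M$ be a matching whose ends in $A$ form $J$, and let $a\in A\setminus J$.
  Then $J\cup\{a\}$ is dependent if and only if
  some $z\in B$ lies on every path from a root to $a$ in $D(M)$.
  Consequently, Step 1 takes $\OO(m)$ time.
\end{lemma}

\begin{proof}
Suppose that $\emptyset\ne X\subseteq J\cup\{a\}$ and $|\Gamma(X)|\le|X|$.
Then $a\in X$, and $\Gamma(X)$ has at most one vertex outside $M[X\setminus\{a\}]$.
The set $X\cup M[X\setminus\{a\}]$ contains no root, and every arc entering it starts at that vertex.
This gives $z$ (any $z$ will do if no arc enters).

Conversely, given $z$, let $X$ be the set of vertices of $A$ from which $a$ is reachable in $D(M)-z$.
No arc leaves $A\setminus J$, so $a\in X\subseteq J\cup\{a\}$.
If $bx$ is an arc with $x\in X$ and $b\ne z$, then $b$ is not a root,
and its partner belongs to $X\setminus\{a\}$.
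Hence $\Gamma(X)\subseteq M[X\setminus\{a\}]\cup\{z\}$, and $|\Gamma(X)|\le|X|$.

Finally, add a vertex $r$ with an arc to every root.
If a vertex of $J$ separates $r$ from $a$, then so does its partner.
Thus $Z$ can be read off the dominator tree.
\end{proof}

\begin{lemma}\label{lem:half}
  Let $M'$ be any matching of $G[J\cup Z\cup B]$ covering $J$, not necessarily maximum.
  Then Step 3 is well defined, keeps $J$ independent, and increases $|J|$ by at least $|Y|/2$.
\end{lemma}

\begin{proof}
Let $S$ be a source other than a root.
Every vertex of $J\cup Y$ has degree at least two in $G$,
so every vertex except the roots has an entering arc.
Hence $|S|\ge2$.
For $ab\in M'$, the arc $ab$ is the only arc leaving $a$ and the only arc entering $b$.
So $S=X\cup M'[X]$, where $X:=S\cap A$.
As no arc enters $S$, we have $\Gamma(X)=M'[X]$, and $X$ is dependent.
But $J$ and all the sets $J\cup\{a\}$ with $a\in Y$ are independent.
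Thus $|X\cap Y|\ge2$, and at most $|Y|/2$ vertices are selected.

Let $a$ be the vertex selected in $S$.
Its partner $b$ becomes a root.
A simple path starting at $b$ contains neither $a$ (except as its last vertex)
nor a vertex of another source.
So every unselected vertex that was reachable from $S$ is now reachable from a root.
Every vertex was reachable from some source, and Lemma~\ref{lem:reach} applies.
\end{proof}

The procedure stops only when $J$ is a maximal independent set, that is, a base.

\subsection{Running time analysis}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We compute a maximum matching of $G$ and stop if $G$ is DM-irreducible.
Otherwise we run Procedure Base on one or both sides and apply Lemma~\ref{lem:formula}.

Consider an execution of Steps 1--3 that starts with $g:=\rho(A)-|J|>0$.
Let $k$ be the value of $|Y|$ for a maximum matching $M'$.
A base containing $J$ lies in $J\cup Z$ and is covered by a matching, so $k\ge g$.
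Lemma~\ref{lem:half} gives $k\le2g$.

(a) By Lemma~\ref{lem:half}, each execution at least halves $g$.
Thus Step 2 is executed at most $\lfloor\log_2\ell\rfloor+1$ times per side.
Apart from one maximum matching computation, each execution takes $\OO(m)$ time.
Theorem~\ref{thm:flow} now gives the bound $\OO(n)+m^{1+o(1)}$.

(b) In Step 2, run Hopcroft--Karp phases starting from $M$.
Stop as soon as the matching is maximum or the number $p$ of completed phases satisfies $p|Y|\ge\ell$.
Since $k-|Y|\le\ell/p$, we stop with $|Y|\ge k/2\ge g/2$.
So Step 3 reduces $g$ to at most $3g/4$.
There are at most $k+1\le2g+1$ phases.
Moreover, $p\ge2\ell/g$ implies $|Y|\ge g/2$ and hence $p|Y|\ge\ell$.
Therefore the number of phases is $\OO(\min\{g,\ell/g\})$.
As $g$ decreases geometrically, these numbers sum to $\OO(\sqrt\ell)$.
\end{proof}

\subsection{Proof of the converse (Theorem~\ref{thm:converse})}
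Add one vertex to each side of $H$, adjacent to all $p+1$ vertices of the other side,
and call the result $G$.
If $H$ has a perfect matching, then $\opt(G)=0$ by Lemma~\ref{lem:DM}(a).
Otherwise, let $\nu<p$ be the maximum size of a matching in $H$.
By Hall's theorem, $G$ is not DM-irreducible,
and a subset of one side is independent exactly when its old vertices can be covered by a matching of $H$.
So both sides have rank $\nu+1$ and no isolated vertex.
Lemma~\ref{lem:formula} gives $\opt(G)=p-\nu$. \qed

\section{Graphic Matroid Intersection}\label{sec:gmi}
In this section $E$ denotes the edge set of an instance of Problem (GMI), $m:=|E|$, and
\[\alpha:=2\bigl(\lfloor\log_2(2m+1)\rfloor+1\bigr).\]
We first build a network whose flows describe the forest polytope around a given forest
up to the factor $\alpha$.
A flow need not give a better solution, but it proves that its support contains one.
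The algorithm arranges for this support to be small and searches it recursively.

\subsection{Routing around a forest}\label{sec:route}
Let $H$ be a multigraph on $E$ without isolated vertices, and let $I$ be a forest.
Join a new vertex by a {\em dummy edge} to one vertex in each component of the spanning subgraph $I$.
This extends $I$ to a spanning tree $T$ on at most $2m+1$ vertices.

Take a centroid decomposition of $T$.
That is, $T$ is the only {\em piece} of the first level.
In each piece $Q$ choose a vertex $z_Q$ such that each component of $Q-z_Q$
has at most half of the vertices of $Q$; these components are pieces of the next level.
There are at most $\alpha/2$ levels, and the pieces of one level are vertex-disjoint.

Define an acyclic digraph $R(I)$ as follows.
Its nodes are the edges in $E\cup T$ and the pairs $(Q,v)$ with $v$ a vertex of $Q-z_Q$.
\begin{itemize}
  \setlength{\itemsep}{.5mm}
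\item Let $v'$ be the neighbor of $v$ on the path in $Q$ from $v$ to $z_Q$.
  There is an arc from $(Q,v)$ to the tree edge $vv'$, and an arc from $(Q,v)$ to $(Q,v')$ if $v'\ne z_Q$.
\item For a non-loop $f=uv\in E\setminus I$, let $Q_f$ be the smallest piece containing $u$ and $v$.
  There are arcs from $f$ to those of $(Q_f,u)$ and $(Q_f,v)$ that are nodes.
\end{itemize}
The digraph $R(I)$ can be built in $\OO(m\alpha)$ time.
The $u$--$v$ path of $T$ passes through $z_{Q_f}$.
Hence, for $f\in E\setminus I$ and $e\in T$, there is exactly one $f$--$e$ path in $R(I)$
if $e$ lies on the fundamental cycle of $f$, and none otherwise.

\begin{definition}
  A set $S\subseteq E$ is {\em routable} for $I$ if $R(I)$ has node-disjoint paths,
  one starting at each element of $S\setminus I$, each ending in $S\cap I$ or at a dummy edge.
  Such paths partition $S$ into {\em exchanges}:
  the ends in $E$ of one path form an exchange,
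  and each remaining element of $S\cap I$ forms an exchange by itself.
\end{definition}

An exchange has at most two elements, and any union of exchanges is routable.

\begin{lemma}\label{lem:route}\leavevmode
  \begin{enumerate}
    \setlength{\itemsep}{0mm}
  \item[{\rm (a)}] If $I\sd S$ is a forest, then $S$ is routable.
  \item[{\rm (b)}] If $S$ is routable, then $(1-1/\alpha)\chi_I+(1/\alpha)\chi_{I\sd S}\in P(H)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
(a) Extend $I\sd S$ by edges of $T$ to a spanning tree $T'$.
Then $T'\setminus T=S\setminus I$, and $T\setminus T'$ consists of dummy edges and elements of $S\cap I$.
Consider the matrix over ${\rm GF}(2)$ whose entry at $f\in T'\setminus T$ and $e\in T\setminus T'$
indicates whether $e$ lies on the fundamental cycle of $f$.
It is nonsingular because $T'$ is a spanning tree.
Its entries count the $f$--$e$ paths in $R(I)$.
By the Lindstr\"om--Gessel--Viennot lemma~\cite{Lindstrom}, its determinant is the parity of the number of
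systems of node-disjoint paths from $T'\setminus T$ to $T\setminus T'$.
Hence such a system exists.

\medskip
(b) For $f\in S\setminus I$, let $e_f\in T$ be the end of its path. Put
\[x:=\chi_T+\frac1\alpha\sum_{f\in S\setminus I}\bigl(\chi_{\{f\}}-\chi_{\{e_f\}}\bigr).\]
The vector in (b) is nonnegative and at most $x$ on $E$.
So it suffices to check the inequalities of Theorem~\ref{thm:Edmonds} for $x$
in the graph with the dummy edges.
Fix a nonempty vertex set $X$, and let $\kappa$ be the number of components of $T[X]$.
Call $f\in S\setminus I$ {\em bad} if both ends of $f$ are in $X$ but some end of $e_f$ is not.
Since $T[X]$ has $|X|-\kappa$ edges, we need only show that at most $\alpha(\kappa-1)$ edges are bad.

For a piece $Q$, let $\kappa_Q$ be the number of components of $T[X]$ that meet $Q$.
Each of them meets $Q$ in a subtree, whose vertex closest to $z_Q$ we call its top.
Let $f$ be bad with $Q_f=Q$.
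The path of $T$ between its ends contains $e_f$, so $\kappa_Q\ge2$.
The path of $f$ in $R(I)$ starts at a vertex of $X$ and moves toward $z_Q$,
and the tree edge $e_f$ that it reaches is not in $T[X]$.
It therefore visits a node $(Q,y)$ where $y$ is a top.
The paths are node-disjoint, so at most $\kappa_Q\le2(\kappa_Q-1)$ bad edges have $Q_f=Q$.

There are at most $\alpha/2$ levels, so it remains to show that
\begin{equation}\label{eq:level}
  \sum_Q(\kappa_Q-1)\le\kappa-1,
\end{equation}
where $Q$ ranges over the pieces of one level that meet $X$.
Start with the edges of $T[X]$, and add the edges of these pieces one piece at a time.
If two vertices of $Q$ lie in different components of $T[X]$,
then the path of $T$ between them lies in $Q$ and has an edge outside $T[X]$.
They are thus disconnected until $Q$ is added.
So adding $Q$ reduces the number of components meeting $X$ by at least $\kappa_Q-1$.
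This number starts at $\kappa$ and stays positive, which proves \eqref{eq:level}.
\end{proof}

\subsection{Pairs of forests and moves}\label{sec:pairs}
We shall allow the forests in $H_1$ and $H_2$ to differ, at a price.
Fix $w_1,w_2\colon E\to\ZZ$, a positive integer $\mu$, and a set $\Lambda\subseteq E$.
For $x=(x_1,x_2)\in\RR^E\times\RR^E$, define the concave function
\[\Phi(x):=w_1\cdot x_1+w_2\cdot x_2-\mu\|x_1-x_2\|_1.\]
The {\em mismatches} of a pair $I=(I_1,I_2)$ of sets are the elements of $I_1\sd I_2$.
The pair is {\em feasible} if each $I_i$ is a forest of $H_i$ and all mismatches lie in $\Lambda$.
Let $\gap(I)$ be the maximum of $\Phi(J)-\Phi(I)$ over feasible pairs $J$.
We take symmetric differences of pairs coordinatewise, and write $|I|:=|I_1|+|I_2|$.

For $\Lambda=\emptyset$, maximizing $\Phi$ is Problem (GMI) with weight $w_1+w_2$.
For $\Lambda=E$, it is an instance of Problem (GMI) with $3m$ elements, by the following {\em encoding}.
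Replace each $e$ by elements $e^0,e^1,e^2$ of weights $w_1(e)+w_2(e)$, $w_1(e)-\mu$, and $w_2(e)-\mu$.
In the graph $\hat H_i$, the elements $e^0$ and $e^i$ are parallel copies of the edge $e$ of $H_i$,
and $e^{3-i}$ is an isolated edge.
A common forest $Z$ of $\hat H_1$ and $\hat H_2$ projects to the pair $J$ with
$J_i:=\{\,e\mid e^0\in Z\text{ or }e^i\in Z\,\}$, and $\Phi(J)$ is at least the weight of $Z$.
Every pair $J$ of forests is the projection of a common forest of weight exactly $\Phi(J)$.

\begin{definition}
  A {\em move} at a feasible pair $I$ is a pair $S=(S_1,S_2)$ such that
  each $S_i$ is routable for $I_i$ in $H_i$ and all mismatches of $I\sd S$ lie in $\Lambda$.
  Its {\em support} is $S_1\cup S_2$, and $\gain(S):=\Phi(I\sd S)-\Phi(I)$.
  It {\em repairs} a mismatch $e$ of $I$ if $e$ is not a mismatch of $I\sd S$.
\end{definition}

The sets $I_i\sd S_i$ need not be forests. Nevertheless, moves approximate the gap.

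\begin{lemma}\label{lem:move}
  Let $I$ be a feasible pair.
  \begin{enumerate}
    \setlength{\itemsep}{0mm}
  \item[{\rm (a)}] For every feasible pair $J$, the pair $I\sd J$ is a move.
  \item[{\rm (b)}] For every move $S$, there is a random feasible pair $J$ with $I_i\sd J_i\subseteq S_i$
    for $i=1,2$ and ${\mathbb E}[\Phi(J)]-\Phi(I)\ge\gain(S)/\alpha$.
    Each mismatch repaired by $S$ is repaired by $I\sd J$ with probability exactly $1/\alpha$.
  \end{enumerate}
  In particular, the maximum gain of a move lies between $\gap(I)$ and $\alpha\cdot\gap(I)$.
\end{lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{lem:route}(a).
For (b), put $x:=(1-1/\alpha)I+(1/\alpha)(I\sd S)$.
Then $x_i\in P(H_i)$ by Lemma~\ref{lem:route}(b).
Define $y(e^0):=\min\{x_1(e),x_2(e)\}$ and $y(e^i):=x_i(e)-y(e^0)$ for $i=1,2$.
This vector lies in $P(\hat H_1)\cap P(\hat H_2)$.
By Theorem~\ref{thm:Edmonds} it is the mean of a random common forest, whose projection we call $J$.
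At least one of $y(e^1)$ and $y(e^2)$ is zero, so
\[\Pr[e\in J_i]=x_i(e)\quad\text{and}\quad\Pr[e\in J_1\sd J_2]=|x_1(e)-x_2(e)|.\]
It follows that $J$ is feasible, that $I_i\sd J_i\subseteq S_i$,
and that the repair probability is as stated.
Finally, ${\mathbb E}[\Phi(J)]=\Phi(x)\ge\Phi(I)+\gain(S)/\alpha$ by concavity.
\end{proof}

\begin{lemma}\label{lem:network}
  One minimum-cost flow computation on $\OO(m\alpha)$ arcs finds a move of maximum gain,
  together with its exchanges.
  Given a mismatch $e$, one such computation also finds, among the moves repairing $e$,
  a move $S$ of maximum gain and, subject to this, of minimum $|S|$.
\end{lemma}

\begin{proof}
Let $R_1$ be $R(I_1)$ for $H_1$, and let $R_2$ be $R(I_2)$ for $H_2$ with all arcs reversed.
Give their nodes capacity one, and write $e_i$ for the node of $e\in E$ in $R_i$.
Add a node $s$, a node for each $e\in E$, and the following arcs of capacity one.
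Arcs with no stated profit have profit zero.
\begin{center}
\begin{tabular}{lll}
  \toprule
  & $i=1$ & $i=2$\\
  \midrule
  $e\notin I_i$ & $e\to e_1$, profit $w_1(e)$ & $e_2\to e$, profit $w_2(e)$\\
  $e\in I_i$ & $e_1\to e$, profit $-w_1(e)$ & $e\to e_2$, profit $-w_2(e)$\\
  $e\in I_i$ & $s\to e_1$ & $e_2\to s$\\
  $d$ a dummy edge in $R_i$ & $d\to s$ & $s\to d$\\
  \bottomrule
\end{tabular}
\end{center}
Put $\delta_e:=\chi_{I_1}(e)-\chi_{I_2}(e)$.
For $e\in\Lambda$, add a link that carries an amount $t_e\in[-2,2]$ from $s$ to $e$
with profit $\mu(|\delta_e|-|\delta_e+t_e|)$.
This profit is concave with an integer breakpoint, so the link can be represented by four unit arcs.
For $e\notin\Lambda$, put $t_e:=0$.

Given an integral circulation, let $S_i$ be the set of elements $e$
for which the arc between $e$ and $e_i$ carries flow.
The flow in $R_i$ consists of node-disjoint paths showing that $S_i$ is routable.
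Conservation at the node $e$ says that $\delta_e+t_e=\chi_{I_1\sd S_1}(e)-\chi_{I_2\sd S_2}(e)$.
Thus $S$ is a move, and its gain is the profit of the circulation.
Conversely, every move arises in this way.
So a circulation of maximum profit gives the first assertion.

For the second, fix $t_e=-\delta_e$, multiply all profits by $2m+1$,
and subtract one from the profit of each arc in the first two rows of the table.
A repairing move exists, since $e$ can be deleted from the forest that contains it.
\end{proof}

The same network yields a weight splitting in the sense of Frank~\cite{Frank}.

\begin{lemma}\label{lem:split}
  Let $I$ be a maximum-weight common forest for $u\colon E\to\ZZ$.
  One minimum-cost flow computation on $\OO(m\alpha)$ arcs finds integer vectors with $u_1+u_2=u$
  such that $I$ is a maximum-weight forest of $H_i$ for $u_i$ $(i=1,2)$.
\end{lemma}

\begin{proof}
Take $w_1=u$, $w_2=0$, and $\Lambda=\emptyset$.
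By Lemma~\ref{lem:move}, no move at $(I,I)$ has positive gain,
so the network above has no directed cycle of positive profit.
Hence there is an integer potential $\pi$ with $\pi(s)=0$ such that
the profit of every arc $a\to b$ is at most $\pi(b)-\pi(a)$.
It is found by a single-source shortest path computation with negative lengths,
which is a special case of minimum-cost flow.

Put $u_1(e):=u(e)+\pi(e)$ and $u_2(e):=-\pi(e)$.
Every exchange for $I$ in $H_i$ gives a path in the network between its two elements,
or between its only element and $s$.
Summing the potential inequalities along this path gives
$u_i(f)\le u_i(e)$ for an exchange $\{f,e\}$, $u_i(f)\le0$ for an exchange $\{f\}$,
and $u_i(e)\ge0$ for an exchange $\{e\}$, where $f\notin I$ and $e\in I$.
By Lemma~\ref{lem:route}(a), no forest of $H_i$ has larger $u_i$-weight than $I$.
\end{proof}

\subsection{Algorithm description}\label{sec:alg}
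Let $m_0$ be the number of elements of the original instance, and put
\[K:=2^{7+\lceil\sqrt{\log_2m_0}\rceil}.\]
This value is used at all depths of the recursion.
An instance with $m<K^2\alpha$ is solved by any strongly polynomial
weighted matroid intersection algorithm, such as that of \cite{Frank}.
Larger instances are solved by scaling, with Procedure Refine below as one phase.

For a current pair $I$ with $\Lambda=E$, to {\em improve along} a move $S$ with support $U$
means to replace $I$ by a best feasible pair that agrees with $I$ outside $U$.
To find it, contract $I_i\setminus U$ in $H_i$, delete all other edges outside $U$,
and apply the encoding.
This is an instance of Problem (GMI) with $3|U|$ elements, which we solve recursively.
By Lemma~\ref{lem:move}(b), the objective increases by at least $\gain(S)/\alpha$.

\begin{description}
  \setlength{\itemsep}{.5mm}
\item[\underline{Procedure Refine}]
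\item[Input:] Integer vectors $u$ and $d$ with $\|d\|_\infty\le5$,
  and a maximum-weight common forest $I^*$ for $u$.
\item[Output:] An integer vector $d'$ with $\|d'-d\|_\infty\le2$,
  and a maximum-weight common forest for $u+d'$.
\item[Step 0.] Compute $u_1,u_2$ by Lemma~\ref{lem:split}.
  For each $i$, sort the distinct values of $u_i$ together with $0$.
  Keeping $0$ fixed, shorten each interval between consecutive values to length $8m$ if it is longer.
  Call the resulting vector $\bar u_i$. Set
  \[w_1\leftarrow\bar u_1+d,\quad w_2\leftarrow\bar u_2,\quad
    \mu\leftarrow\lfloor m/(K^2\alpha)\rfloor,\quad\Lambda\leftarrow E,\quad I\leftarrow(I^*,I^*).\]
\item[Step 1.] While the maximum gain $\gamma$ of a move exceeds $8K\mu$,
  find a move with gain at least $\gamma/(2K)$ and support of size at most $6m/K$
  (Claim~\ref{cl:cut}), and improve along it.
\item[Step 2.] Let $\tilde I$ be the current pair.
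  Define $w_i'$ by adding $1$ to $w_i$ on $\tilde I_i$ and subtracting $1$ elsewhere.
  From now on use the objective $\Phi'$ defined by $w_1',w_2'$, and $\mu$.
  While a move of positive gain exists, improve along a move of maximum gain.
\item[Step 3.] While $I$ has a mismatch $e$, do the following.
  Set $\Lambda\leftarrow I_1\sd I_2$.
  Among the moves repairing $e$, find a move $S$ of maximum gain and, subject to this, of minimum $|S|$.
  Set $I\leftarrow I\sd S$.
\item[Step 4.] Return $d':=w_1'+w_2'-\bar u_1-\bar u_2$ and the common forest $I_1=I_2$.
\end{description}

The complete algorithm is as follows.
\begin{description}
  \setlength{\itemsep}{.5mm}
\item[\underline{Algorithm GMI$(H_1,H_2,w)$}]
\item[Step 0.] Take the least integers $p,q\ge0$ with $2^p>2m$ and $2^q>2^p\|w\|_\infty$.
  Put $w^{(j)}:=\lfloor2^{p-j}w\rfloor$.
  Set $u\leftarrow0$ and $I^*\leftarrow\emptyset$.
\item[Step 1.] For $j=q-1,\dots,0$, set $u\leftarrow2u$ and call Refine with $d:=w^{(j)}-u$.
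  Replace $u$ by $u+d'$ and $I^*$ by the returned forest.
\item[Step 2.] Return $I^*$.
\end{description}

\subsection{Correctness}
By induction on $m$, we may assume that recursive calls on smaller instances are answered correctly.
We go through the steps of Refine in order.
Note that $\mu\ge1$ and $\|\bar u_i\|_\infty\le8m^2$.

\begin{claim}\label{cl:compress}
  $I^*$ is a maximum-weight forest of $H_i$ for $\bar u_i$.
  If $\|d'\|_\infty\le7$, then every maximum-weight common forest for $\bar u_1+\bar u_2+d'$
  is also one for $u+d'$.
\end{claim}

\begin{proof}
Since $I^*$ is optimal for $u_i$, it has no element of negative weight,
and it contains a maximal forest of $\{u_i>t\}$ for every $t\ge0$.
For any forest $J$ of $H_i$,
\[u_i(I^*)-u_i(J)=\int_0^\infty\bigl(|I^*\cap\{u_i>t\}|-|J\cap\{u_i>t\}|\bigr)\,dt
  +\int_{-\infty}^0|J\cap\{u_i<t\}|\,dt.\]
This is a combination of the interval lengths of Step 0 with nonnegative integer coefficients.
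The same coefficients, with the shortened lengths, give $\bar u_i(I^*)-\bar u_i(J)$.
This proves the first assertion.

For a common forest $J$, put $\lambda(J):=u(I^*)-u(J)$,
and define $\bar\lambda(J)$ in the same way from $\bar u_1+\bar u_2$.
We have just seen that $\bar\lambda(J)\le\lambda(J)$, with equality if $\bar\lambda(J)<8m$.
Let $J^*$ maximize $d'(J)-\bar\lambda(J)$.
Comparison with $I^*$ gives $\bar\lambda(J^*)\le7m$, so $\bar\lambda(J^*)=\lambda(J^*)$.
Hence $J^*$ also maximizes $d'(J)-\lambda(J)$.
\end{proof}

By the first assertion and $\|d\|_\infty\le5$, every pair $J$ of forests satisfies
\begin{equation}\label{eq:upper}
  \Phi(J)+\mu|J_1\sd J_2|\le\Phi(I^*,I^*)+5m.
\end{equation}

\begin{claim}\label{cl:cut}
  The move required in Step 1 can be obtained in $\OO(m)$ time from the exchanges of a move of maximum gain.
  Step 1 ends after $\OO(K\alpha\log m)$ iterations with $\gap(\tilde I)\le8K\mu$.
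\end{claim}

\begin{proof}
Let $S$ have maximum gain $\gamma>8K\mu$.
Form a multigraph whose vertices are the at most $2m$ exchanges of $S_1$ and of $S_2$.
For each $e\in S_1\cap S_2$, join the two exchanges containing $e$.
All degrees are at most two.
List the vertices component by component, following each path or cycle,
and cut the list into $K$ intervals with at most $\lceil2m/K\rceil\le3m/K$ exchanges each.
Fewer than $2K$ edges join different intervals.

Since $\Lambda=E$, the exchanges in each interval form a move, whose support has at most $6m/K$ elements.
The gain of a move is a sum of contributions of single elements.
An element contributes the same to these $K$ moves in total as to $S$,
unless its two exchanges lie in different intervals.
In that case only its mismatch term changes, by $2\mu$.
So the $K$ gains sum to at least $\gamma-4K\mu\ge\gamma/2$, and one of them is at least $\gamma/(2K)$.

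As $\gamma\ge\gap(I)$, each iteration multiplies the gap by at most $1-1/(2K\alpha)$.
The gap is an integer, it is initially at most $5m$ by \eqref{eq:upper},
and it is positive whenever $\gamma>0$.
This bounds the number of iterations.
At the end, $\gap(\tilde I)\le\gamma\le8K\mu$.
\end{proof}

The perturbation in Step 2 charges for leaving $\tilde I$, which keeps all useful moves small.

\begin{claim}\label{cl:near}
  Every move used in Step 2 has support of size at most $16m/K$.
  Step 2 ends after $\OO(\alpha\log m)$ iterations with a pair
  that maximizes $\Phi'$ and has at most $10K^2\alpha$ mismatches.
\end{claim}

\begin{proof}
For every pair $J$ of sets,
\begin{equation}\label{eq:prox}
  \Phi'(J)-\Phi'(\tilde I)=\Phi(J)-\Phi(\tilde I)-|J\sd\tilde I|.
\end{equation}
Let $g\le8K\mu$ be the gap of $\tilde I$ for $\Phi$.
The current pair $I$ satisfies $\Phi'(I)\ge\Phi'(\tilde I)$.
By \eqref{eq:prox}, we get $\Phi(I)\ge\Phi(\tilde I)$ and $|I\sd\tilde I|\le g$.

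Let $S$ be a move of positive gain for $\Phi'$.
Its gain for $\Phi$ is at most $\alpha g$ by Lemma~\ref{lem:move}.
By \eqref{eq:prox}, that gain is larger than
\[|I\sd S\sd\tilde I|-|I\sd\tilde I|\ \ge\ |S|-2|I\sd\tilde I|\ \ge\ |S|-2g.\]
Hence $|S|\le(\alpha+2)g\le16\alpha K\mu\le16m/K$.

The gap for $\Phi'$ starts at most $g\le5m$,
and each iteration multiplies it by at most $1-1/\alpha$.
So the step ends after $\OO(\alpha\log m)$ iterations with gap zero.
Finally, $\Phi(I)\ge\Phi(\tilde I)\ge\Phi(I^*,I^*)$,
and \eqref{eq:upper} gives $|I_1\sd I_2|\le5m/\mu\le10K^2\alpha$.
\end{proof}

\begin{claim}\label{cl:repair}
  Throughout Step 3, $I$ is a pair of forests that maximizes $\Phi'$
  among the pairs of forests whose mismatches lie in $I_1\sd I_2$.
  Step 3 has at most $10K^2\alpha$ iterations.
\end{claim}

\begin{proof}
The assertion holds initially by Claim~\ref{cl:near}.
Suppose that it holds before an iteration, and let $S$ be the chosen move.
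Take the random pair $J$ of Lemma~\ref{lem:move}(b).
Each outcome gives a move $I\sd J$, whose gain is at most $0$ because $I$ is optimal.
With probability $1/\alpha$ this move repairs $e$, and then its gain is at most $\gain(S)$.
But its expected gain is at least $\gain(S)/\alpha$.
So every outcome that repairs $e$ has gain exactly $\gain(S)$.
Such an outcome has $I_i\sd J_i\subseteq S_i$, and the minimality of $|S|$ forces $J=I\sd S$.

Thus $I\sd S$ is feasible.
By Lemma~\ref{lem:move}(a), it is optimal among the pairs of forests
whose mismatches lie in $\Lambda\setminus\{e\}$.
This preserves the assertion and reduces the number of mismatches.
\end{proof}

In Step 4, therefore, $I_1=I_2$ is a maximum-weight common forest for
$w_1'+w_2'=\bar u_1+\bar u_2+d'$.
Clearly $\|d'-d\|_\infty\le2$, and Claim~\ref{cl:compress} shows that Refine is correct.

Now consider Algorithm GMI.
Initially $\|u-w^{(q)}\|_\infty\le1$.
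Since $w^{(j)}-2w^{(j+1)}\in\{0,1\}^E$, induction shows that each call of Refine has $\|d\|_\infty\le5$
and leaves $\|u-w^{(j)}\|_\infty\le2$.
At the end, every common forest $J$ satisfies
\[2^p\bigl(w(J)-w(I^*)\bigr)\le u(J)-u(I^*)+2m\le2m<2^p.\]
As $w$ is integral, $I^*$ is optimal.

\subsection{Running time analysis}
By Claims~\ref{cl:cut}--\ref{cl:repair}, one call of Refine makes $\OO(K\log^2m_0)$ recursive calls,
each with at most $48m/K$ elements.
It also computes $\OO(K^2\log^2m_0)$ minimum-cost flows on $\OO(m\alpha)$ arcs,
and spends $\OO(m\alpha)$ further time per flow.
Owing to Step 0, all weights in recursive instances are $\OO(m_0^2)$.
The costs in all flow problems are polynomial in $m_0$,
except for the weight splittings of the original instance.

A recursive instance thus needs $\OO(\log m_0)$ phases.
It has at most $cK\log^3m_0$ children, for an absolute constant $c$.
Since $K=m_0^{o(1)}$, Theorem~\ref{thm:flow} shows that a recursive instance with $m$ elements
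costs $m\cdot m_0^{o(1)}$ time apart from its children.
This also holds for the instances with $m<K^2\alpha$.

Consider one phase of the original instance.
The instances at depth $j$ below it have at most
\[(cK\log^3m_0)^j\cdot m_0(48/K)^j=m_0\,(48c\log^3m_0)^j\]
elements in total.
Since $K/48\ge2^{\sqrt{\log_2m_0}}$, the depth is at most $\sqrt{\log_2m_0}$.
So the phase takes $m_0^{1+o(1)}$ time, plus $m_0^{1+o(1)}\log C$ time for its weight splitting.
There are $\OO(\log m_0C)$ phases, which completes the proof of Theorem~\ref{thm:gmi}. \qed

\section{Minimum-Cost Augmentation}\label{sec:cost}
We prove Theorem~\ref{thm:cost} using the reduction of \cite[Sections 4.2 and 4.3]{BIKY}.
Let $c(e)$ be the given cost for $e\in L$, and put $c(e):=0$ for $e\in E$.
By Lemma~\ref{lem:DM}(c), it suffices to find a cheapest forest in $G+L$
in which every vertex of $V^+$ has degree two.
There is none if $m+|L|<2\ell$, so assume otherwise.

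Take a first and a second copy of every edge in $E\cup L$.
In $H_1$, both copies join the ends of the original edge.
In $H_2$, for each $u\in V^+$, the first copies of the edges at $u$ form a bundle of parallel edges,
and so do the second copies; all bundles are vertex-disjoint.
The common forests of $H_1$ and $H_2$ then project exactly onto the forests of $G+L$
with degree at most two at each vertex of $V^+$.

Give both copies of $e$ the weight $2\ell C+1-c(e)$.
Every common forest has cost at most $2\ell C$.
Hence a common forest of maximum weight has maximum size and, subject to this, minimum cost.
If it has fewer than $2\ell$ elements, there is no solution.
Otherwise its edges from $L$ form an optimal solution.
The running time follows from Theorem~\ref{thm:gmi}. \qed

\begin{thebibliography}{99}
\setlength{\itemsep}{0mm}
\bibitem{AK} P.~Arkhipov and V.~Kolmogorov:
  Faster algorithms for packing forests in graphs and related problems. arXiv:2409.20314.
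\bibitem{BB} M.~Ba\"iou and F.~Barahona:
  On some algorithmic aspects of hypergraphic matroids. arXiv:2111.05699.
\bibitem{BIKY} K.~B\'erczi, S.~Iwata, J.~Kato, and Y.~Yamaguchi:
  Making bipartite graphs DM-irreducible. {\em SIAM J. Discrete Math.}, 32 (2018), 560--590. arXiv:1612.08828.
\bibitem{BMNT} J.~Blikstad, S.~Mukhopadhyay, D.~Nanongkai, and T.-W.~Tu:
  Fast algorithms via dynamic-oracle matroids. {\em Proc. STOC}, 2023.
\bibitem{Flow} J.~van den Brand, L.~Chen, R.~Kyng, Y.~P.~Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva, and A.~Sidford:
  A deterministic almost-linear time algorithm for minimum-cost flow. {\em Proc. FOCS}, 2023.
\bibitem{Dom} A.~L.~Buchsbaum, L.~Georgiadis, H.~Kaplan, A.~Rogers, R.~E.~Tarjan, and J.~R.~Westbrook:
  Linear-time algorithms for dominators and other path-evaluation problems.
  {\em SIAM J. Comput.}, 38 (2008), 1533--1573.
\bibitem{CS} K.~Chandrasekaran and H.~Sagar:
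  Canonical cut hierarchy in almost-linear time via reduction to max-flow. arXiv:2611.08466.
\bibitem{Edmonds} J.~Edmonds:
  Submodular functions, matroids, and certain polyhedra.
  {\em Combinatorial Structures and Their Applications}, Gordon and Breach, 1970, 69--87.
\bibitem{ET} K.~P.~Eswaran and R.~E.~Tarjan:
  Augmentation problems. {\em SIAM J. Comput.}, 5 (1976), 653--665.
\bibitem{FLSW} H.~Fleischmann, J.~Li, T.~Saranurak, and B.~Wang:
  Directed global minimum cut in almost-linear time. arXiv:2610.10898.
\bibitem{Frank} A.~Frank:
  A weighted matroid intersection algorithm. {\em J. Algorithms}, 2 (1981), 328--336.
\bibitem{GX} H.~N.~Gabow and Y.~Xu:
  Efficient algorithms for independent assignment on graphic and linear matroids.
  {\em Proc. FOCS}, 1989, 106--111.
\bibitem{Gholami} I.~Gholami, M.~T.~Hajiaghayi, M.~JafariRaviz, A.~Kaviani, S.~Mohammadkhani, and A.~Shahrezaei:
  Constructive arboricity in almost-linear time for dense graphs. arXiv:2610.13937.
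\bibitem{HK} J.~E.~Hopcroft and R.~M.~Karp:
  An $n^{5/2}$ algorithm for maximum matchings in bipartite graphs. {\em SIAM J. Comput.}, 2 (1973), 225--231.
\bibitem{Lindstrom} B.~Lindstr\"om:
  On the vector representations of induced matroids. {\em Bull. London Math. Soc.}, 5 (1973), 85--90.
\bibitem{Lorea} M.~Lorea:
  Hypergraphes et matro\"ides. {\em Cahiers Centre \'Etudes Rech. Op\'er.}, 17 (1975), 289--291.
\bibitem{NY} R.~Norose and Y.~Yamaguchi:
  Approximation and FPT algorithms for finding DM-irreducible spanning subgraphs. arXiv:2404.17927.
\bibitem{Schrijver} A.~Schrijver:
  {\em Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.
\bibitem{Terao} T.~Terao:
  Faster graphic matroid parity: Breaking the $nm$ time complexity barrier. arXiv:2611.02287.
\end{thebibliography}

\end{document}
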